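\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\langle\tau\rangle}
\newcommand{\lt}{\langle t\rangle}
\begin{document}
\title[Blow up of small elastic waves]
{Blow up of all small compactly supported elastic waves
in generic isotropic solids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Blow up; Lifespan; Nonlinear elastic waves; Multiple speeds}

\begin{abstract}
We consider the equations of motion of an isotropic hyperelastic solid
in three space dimensions. John proved that small radial disturbances
of a genuinely nonlinear solid blow up. We remove the symmetry assumption.
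If the third-order elastic constants lie outside two explicit hyperplanes,
then every nonzero, sufficiently small, smooth disturbance supported in the
unit ball blows up by the time $\exp(C/E)$, where $E$ measures its energy.
No sign condition is imposed on the data or on the material.
The bound is optimal: for divergence-free data of size $\varepsilon$,
the logarithm of the lifespan is of exact order $\varepsilon^{-2}$.
\end{abstract}
\maketitle

\section{Introduction}
We study the lifespan of smooth solutions $u=(u_1,u_2,u_3)$ to
\begin{equation}\label{eq}
\begin{cases}
\partial_t^2u=\dv DW(\nabla u),& t>0,\ x\in\R^3,\\
u(0)=f,\quad \partial_tu(0)=g,
\end{cases}
\end{equation}
where $f,g$ are smooth and supported in $\{|x|\le1\}$.
The stored energy $W(G)$ is smooth on an open set of matrices containing $0$.
Near $0$ it is an isotropic function of the strain
$\mathsf E=(G+G^T+G^TG)/2$, with the expansion
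\begin{equation}\label{W}
W=\frac{1-2c^2}2(\tr\mathsf E)^2+c^2\tr\mathsf E^2
+\frac{a_1}3\tr\mathsf E^3+a_2\tr\mathsf E\,\tr\mathsf E^2
+\frac{a_3}3(\tr\mathsf E)^3+O(|\mathsf E|^4).
\end{equation}
Pressure waves have speed $1$, and shear waves have speed $c\in(0,1)$.
The material is called genuinely nonlinear if
\[
d:=3+2a_1+6a_2+2a_3\ne0.
\]

Let us review what is known. For data of size $\varepsilon$,
John \cite{J88} proved existence up to the time $\exp(C^{-1}/\varepsilon)$;
see also Klainerman and Sideris \cite{KS}.
The equality $d=0$ is the null condition, under which
Agemi \cite{Ag} and Sideris \cite{S00} obtained global small solutions.
For $d\ne0$, John \cite{J84} showed that nontrivial small radial solutions
blow up. Radial motions contain no shear waves.
Outside this class, Tahvildar-Zadeh \cite{TZ} proved blow up for
certain large data, and An, Chen, and Yin \cite{ACY} obtained shocks from
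specially constructed plane waves.
The closest result is due to Jin and Zhou \cite{JZ}.
They proved blow up of small solutions when some elastic constants are
very large and have prescribed signs, and a weighted integral of the data
is positive. That integral vanishes for divergence-free data.

For irrotational gases, Klainerman, Wang, Yang, and Yu \cite{KWYY}
recently proved that every nontrivial compactly supported profile produces
a shock at small amplitude, building on the theory of
Christodoulou \cite{C07}; see also Alinhac \cite{Al99}.
An extension to the full Euler system, for data with a nontrivial pressure
perturbation, is announced in \cite{Full}.
The authors of \cite{KWYY} conjecture that the same phenomenon occurs for
other equations of continuum mechanics.

Our purpose is to prove such a result for generic solids.
Two difficulties arise. First, (\ref{eq}) is a system with two speeds,
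and it does not reduce to wave equations for one acoustical metric.
Second, the data may contain no pressure wave, while shear waves do not
steepen at quadratic order. An argument based on the linear radiation field
then gives nothing.

We deal with the first difficulty by a change of variables that depends
algebraically on the solution. No eikonal equation is solved.
For the second, we show that a shear wave generates a pressure wave whose
averaged potential tends to a nonzero constant behind the front.
The constant is proportional to the energy, as in the memory effect
of Christodoulou \cite{C91}. Such a wave is compressive somewhere,
whichever sign the constant has.

Several techniques are borrowed. The change of variables is the classical
straining of coordinates by Burgers' equation, used for the dispersionless
KP equation in \cite{GKE}. We use Alinhac's good unknown \cite{Al89} and
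ghost weight \cite{Al01}. As in \cite{C07}, the highest energy is allowed to
degenerate, and bounded norms are recovered by descending in order.
Testing against averaged plane waves goes back to Sideris \cite{S85};
see also \cite{JZ}. The lower bound uses the vector field method of
\cite{KS}, \cite{S00}.

After the notation, we state two theorems.
Section 2 collects facts on linear waves.
Section 3 gives estimates near the front which hold as long as the
solution is smooth. The theorems are proved in Sections 4 and 5.

\subsection{Notation}
We write $r=|x|$, $\omega=x/r$, $s=t-r$, $\lt=\sqrt{1+t^2}$,
$\partial=(\partial_t,\nabla)$, and $\|\cdot\|_q$ for the $L^q$ norm. Put
\[
\Sigma(G)=DW(G)+c^2\bigl((\tr G)I-G^T\bigr),\qquad
\mathbb CG=c^2G+(1-c^2)(\tr G)I.
\]
Then $D\Sigma$ is symmetric, and $D\Sigma(0)=\mathbb C$ is positive definite.
The term added to $DW$ is divergence-free when $G=\nabla u$.
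With $N(G)=\Sigma(G)-\mathbb CG$, equation (\ref{eq}) becomes
\[
Lu:=\partial_t^2u-c^2\Delta u-(1-c^2)\nabla\dv u=\dv N(\nabla u).
\]
The quadratic part of $N$ is denoted by $N_2$. We fix
\[
s_0=\frac1{c(1-c)},\qquad T_0=\frac{4(s_0+3)}{1-c},\qquad
\Omega_t=\{x:\ t-|x|\le s_0+1\}.
\]
In Sections 2--4, constants depend only on $W$.

The lifespan $T$ is the supremum of the times up to which (\ref{eq}) has a
$C^\infty$ solution. We use the standard local theory: smooth solutions
vanish for $r\ge t+1$, and they agree with the usual local solution
as long as the latter has small gradient.

\subsection{Two theorems on the lifespan}
Define
\[
\gamma=\int_{-1}^1
\frac{1-2c^2+a_2+(c^2+a_1/4)(1+y^2)}{1-cy}\,dy .
\]
For each $c$, the equations $d=0$ and $\gamma=0$ describe two hyperplanes
in the space of $(a_1,a_2,a_3)$. For example, the St.\,Venant--Kirchhoff
material, $a_1=a_2=a_3=0$, has $d>0$ and $\gamma>0$.

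\begin{theorem}\label{T1}
Suppose $d\ne0$ and $\gamma\ne0$. There exist $\varepsilon_0,C>0$,
depending only on $W$, such that if
$0<\|(\nabla f,g)\|_{H^{23}}\le\varepsilon_0$, then
\[
T\le\exp(C/E),\qquad E:=\|\nabla f\|_2^2+\|g\|_2^2 .
\]
\end{theorem}
The threshold $\varepsilon_0$ does not depend on the shape of the data.
For a fixed shape, we can determine the order of $\log T$.

\begin{theorem}\label{T2}
Fix $(f,g)\ne0$, and let $T_\varepsilon$ be the lifespan for the data
$\varepsilon(f,g)$. There is $C=C(W,f,g)$ such that the following
hold for small $\varepsilon>0$.

{\rm(i)} If $d\ne0$ and $(\dv f,\dv g)\ne0$, then
$C^{-1}\varepsilon^{-1}\le\log T_\varepsilon\le C\varepsilon^{-1}$.

{\rm(ii)} If $\dv f=\dv g=0$, then
$\log T_\varepsilon\ge C^{-1}\varepsilon^{-2}$.
If in addition $d\ne0$ and $\gamma\ne0$, then
$\log T_\varepsilon\le C\varepsilon^{-2}$.
\end{theorem}

\section{Basic facts on linear waves}
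Since $|h_t\cdot(\mathbb C\nabla h)\omega|\le
(|h_t|^2+\mathbb C\nabla h:\nabla h)/2$, smooth functions $h$ with compact
support in $x$ satisfy the exterior energy inequality
\begin{equation}\label{ext}
\|\partial h(t)\|_{L^2(\Omega_t)}\le C\|\partial h(0)\|_2
+C\int_0^t\|Lh(t')\|_{L^2(\Omega_{t'})}dt'.
\end{equation}
We also need two known results.

\begin{lemma}[Duffin \cite{D}]\label{Duf}
If $\partial_t^2\phi=\Delta\phi$ in $\R^{1+3}$, with smooth data supported in
$\{|x|\le R\}$, then $\|\partial_t\phi(t)\|_2=\|\nabla\phi(t)\|_2$ for
$t\ge R$. Consequently, $\|\phi(t)\|_2^2$ is affine on $[R,\infty)$.
\end{lemma}

\begin{lemma}[Bogovski\u\i's operator \cite{CM}]\label{Bog}
If $h$ is smooth, supported in $\{|x|\le1\}$, and has integral zero, then
$h=\dv\mathcal Bh$ for a smooth field $\mathcal Bh$ supported in the same
ball, and $\|\mathcal Bh\|_{H^{k+1}}\le C\|h\|_{H^k}$ for $k=-1,0$.
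\end{lemma}

The constant $\gamma$ enters through the next identity.

\begin{lemma}\label{mem}
Let $\partial_t^2v=c^2\Delta v$ and $\dv v=0$ in $\R^{1+3}$, with smooth data
supported in $\{|x|\le1\}$. Set
$E_v=(\|\partial_tv\|_2^2+c^2\|\nabla v\|_2^2)/2$ and
\[
m(s,\nu)=\int_{\R^3}\nu\cdot N_2\bigl((\nabla v)(s+\nu\cdot x,x)\bigr)\nu\,dx,
\qquad \nu\in S^2 .
\]
Then $m$ is independent of $s$ for $s\ge s_0$, and
$\int_{S^2}m(s_0,\nu)\,d\nu=\pi\gamma E_v/c^2$.
\end{lemma}

{\it Proof.} Use $ct$ as time, and apply the Lorentz transformation with
velocity $c\nu$. The plane $t=s+\nu\cdot x$ becomes
$\tilde t=cs/\sqrt{1-c^2}$. On $\tilde t=0$, the support of $v$ satisfies
$|x|\le1+c|x|$, so $|\tilde x|\le1/(1-c)$ there.
The integrand is a linear combination of squares of solutions to the wave
equation. By Lemma \ref{Duf}, $m$ is affine in $s\ge s_0$.

Next, $v$ is supported in $|r-ct|\le1$ for $t>0$.
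Friedlander's expansion \cite[Section 6.2]{H} gives
\[
\nabla v=r^{-1}a(r-ct,\omega)\otimes\omega+O(t^{-2}),\qquad
E_v=c^2\iint|a(q,\omega)|^2dq\,d\omega .
\]
Here $a\cdot\omega=0$, because $\dv v=0$. On the plane, the variable
$q=r-ct$ satisfies $dq=(1-c\nu\cdot\omega)dr$. Hence
\[
\lim_{s\to\infty}m(s,\nu)=\iint
\frac{\nu\cdot N_2(a\otimes\omega)\nu}{1-c\nu\cdot\omega}\,dq\,d\omega .
\]
The limit is finite, so $m$ is constant for $s\ge s_0$.
For $a\perp\omega$, we compute from (\ref{W})
\[
N_2(a\otimes\omega)=\tfrac12(1-2c^2+a_2)|a|^2I
+(c^2+a_1/4)\bigl(a\otimes a+|a|^2\omega\otimes\omega\bigr).
\]
On the circle $\nu\cdot\omega=y$, the mean of $(a\cdot\nu)^2$ is
$|a|^2(1-y^2)/2$. The integral in $\nu$ of the above quotient is therefore
$\pi\gamma|a|^2$. \qed

\section{Estimates near the front}
Throughout this section we assume $d\ne0$.
Where $\nabla u$ is small, the vector
$V=(\partial_tu,\mathbb C^{-1/2}\Sigma(\nabla u))\in\R^{12}$ solves the
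symmetric system
\[
A^0(V)\partial_tV+A(\nabla)V=0,
\]
where
\begin{gather*}
A^0=\operatorname{diag}\bigl(I,\
\mathbb C^{1/2}D\Sigma(\nabla u)^{-1}\mathbb C^{1/2}\bigr),\qquad A^0(0)=I,\\
A(\xi)(v,Y)=-\bigl((\mathbb C^{1/2}Y)\xi,\ \mathbb C^{1/2}(v\otimes\xi)\bigr).
\end{gather*}
The eigenvalues of $A(\omega)$ are $0,\pm c,\pm1$. The eigenvalue $1$ is
simple, with unit eigenvector
$\ee=2^{-1/2}(\omega,-\mathbb C^{1/2}(\omega\otimes\omega))$.
Let $\Pi$ be the orthogonal projection onto $\ee^\perp$, and let
$K=I-A(\omega)$. Then $K\ee=0$, and $K\ge1-c$ on $\ee^\perp$.
Since $D^3W(0)$ takes the value $d$ on three copies of $\omega\otimes\omega$,
we have
\[
\ee\cdot A(\xi)\ee=\omega\cdot\xi,\qquad
\kappa:=\ee\cdot DA^0(0)[\ee]\ee=\frac d{2\sqrt2}\ne0 .
\]
We write
\[
w=rV=p\,\ee+z,\qquad z=\Pi w .
\]
When $w$ is bounded and $r$ is large,
\begin{equation}\label{pz}
r\dv u=-\frac p{\sqrt2}+O(|z|+r^{-1}),\qquad
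r\,\omega\cdot\partial_tu=\frac p{\sqrt2}+O(|z|).
\end{equation}
The next proposition says that a long lifespan forces a one-sided bound
on $\partial_sp$.

\begin{proposition}\label{front}
Let $\|(\nabla f,g)\|_{H^{22}}\le\eta$, with $\eta$ sufficiently small.
Suppose $T>T_0e^{\tau_1}$ and $0<\tau_2\le\min\{\tau_1,\eta^{-1/4}\}$,
and put $t_2=T_0e^{\tau_2}$. Then
\begin{equation}\label{P1}
|\partial u|+|\nabla^2u|\le C\eta^{1/2}\lt^{-1}
\quad\text{on }\Omega_t,\quad 0\le t\le t_2 .
\end{equation}
Moreover, at $t=t_2$ we have on $\Omega_{t_2}$
\begin{equation}\label{P2}
|z|\le e^{-\tau_2/2},\qquad
\kappa\,\partial_sp\ge-2\bigl(\tau_1^{-1}+e^{-\tau_2/4}\bigr).
\end{equation}
\end{proposition}

The proof occupies the rest of this section. By the local theory,
$T>T_0$, and the derivatives of $V$ of order at most $20$ are $O(\eta)$
for $t\le T_0$.

\subsection{Change of variables}
Put $\tau=\log(t/T_0)$, $\rho=t/r$, and
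$\mathcal D=A(\nabla_\omega)-A(\omega)$, where $\nabla_\omega$ is the
gradient on $S^2$ and the coefficients stand to the left.
The operator $\mathcal D$ is skew-symmetric on $L^2(S^2)$.
The scalar operator $p\mapsto\ee\cdot\mathcal D(p\ee)$ is skew-symmetric and
has no first-order part, so it vanishes.
In the variables $(\tau,s,\omega)$ the system reads
\begin{equation}\label{phys}
A^0w_\tau+\rho\mathcal Dw+t(K+A^0-I)w_s=0,\qquad A^0=A^0(w/r).
\end{equation}
Let $\beta=e^{-\tau/4}$ and $b=-\beta'=\beta/4$.
We replace $s$ by a variable $y$ through
\begin{equation}\label{X}
s=X(\tau,y,\omega)=y+\beta+\kappa\tau p,\qquad
\mu:=X_y=1+\kappa\tau p_y .
\end{equation}
Here $(y,\omega)\in\mathcal M:=[-3,s_0+2]\times S^2$, and $w=0$ for $y\le-2$.
Multiplying (\ref{phys}) by $\mu$, we get in the new variables
\begin{gather}
\mathcal P(w):=\mu(A^0w_\tau+\rho\mathcal Dw)+Bw_y=0,\label{new}\\
B=tK+M,\qquad M=t(A^0-I)-X_\tau A^0-\rho A(\nabla_\omega X).\nonumber
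\end{gather}
With $X$ given by (\ref{X}) and $r=t-X$, this is a closed system for $w$.
It contains no negative power of $\mu$.

Let $Z$ range over $\partial_\tau$, $\partial_y$, and the generators of the
simultaneous rotations of $\omega$ and of $\R^{12}=\R^3\oplus\R^{3\times3}$.
These operators annihilate $\ee$ and commute with $K$ and $\Pi$.
Write $|h|_k=\sum_{|\alpha|\le k}|Z^\alpha h|$.

Our bootstrap assumption on an interval $[0,\tau_*]$, with $T_0e^{\tau_*}<T$,
is that the coordinates (\ref{X}) exist, that $\nabla u$ stays in a fixed
small neighborhood of $0$ at the corresponding points, and that
\begin{equation}\label{boot}
\mu>0,\qquad |w|_{11}\le\eta^{1/2},\qquad |z|_{11}\le\eta^{1/2}e^{-\tau/2}.
\end{equation}
It holds for small $\tau_*$. It implies $|X|\le t/2$ and $\mu\le1+\tau$.

\subsection{Structure of the system}
We claim that
\begin{equation}\label{str}
\ee\cdot\mathcal P=p_\tau+bp_y+\mathcal R_1,\qquad
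t^{-1}\Pi\mathcal P=Kz_y+t^{-1}\mathcal R_2 .
\end{equation}
Here each $\mathcal R_i$ is a finite sum of products of a smooth function of
$(t^{-1},t^{-1}X,t^{-1}w,\omega)$, a monomial in $(\tau,\beta,y)$, and one or
more components of $Z^\alpha p$, $Z^\alpha z$ with $|\alpha|\le1$.
In addition, every term of $\mathcal R_1$ contains a factor $t^{-1}$ or a
factor $Z^\alpha z$.

Only the last assertion needs checking. If we discard all terms with such a
factor, then $\ee\cdot\mathcal P$ reduces to
$\mu p_\tau+(\kappa p-X_\tau)p_y$. This equals $p_\tau+bp_y$, since
$X_\tau=-b+\kappa p+\kappa\tau p_\tau$.

After at most $20$ differentiations of these products, at most one factor has
order greater than $11$. Hence, for $k\le19$,
\begin{equation}\label{tr}
\begin{aligned}
|p_\tau+bp_y|_k&\le C\la^C\bigl(|z|_{k+1}+e^{-\tau/2}|w|_{k+1}\bigr),\\
|z_y|_k&\le C\la^Ct^{-1}|w|_{k+1}.
\end{aligned}
\end{equation}
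Let $\delta$ denote a quantity of the form $C\eta^{1/2}\la^Ce^{-\tau/2}$.
For small $\eta$ it is much smaller than $b$, uniformly in $\tau$.
By (\ref{boot}) and (\ref{tr}),
\begin{equation}\label{low}
p_\tau=-bp_y+O(\delta),\qquad |p_{y\tau}|\le C\eta^{1/2}\beta .
\end{equation}
Inserting this in the definition of $M$, we obtain
\begin{equation}\label{M}
|M-bA^0|\le C\eta^{1/2}\la,\qquad
\ee\cdot M\ee=b-\kappa\tau p_\tau+O(\delta)=b\mu+O(\delta).
\end{equation}
Also,
$\partial_\tau(\mu/\tau)=-\tau^{-2}+\kappa p_{y\tau}\le-\tau^{-2}/2$.
Integrating up to $\tau_*$, where $\mu>0$, gives
\begin{equation}\label{mu}
\mu\ge\frac{\tau_*-\tau}{2\tau_*}.
\end{equation}

\begin{lemma}\label{pos}
Under {\rm(\ref{boot})}, the symmetric matrix $B$ is nonnegative.
\end{lemma}

{\it Proof.} By (\ref{M}), the form $B$ is at least $(1-c)t/2$ on
$\ee^\perp$, and $|\Pi B\ee|\le C\eta^{1/2}\la$.
So there is a unique $\ell$ such that $\ell-\ee\perp\ee$ and
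$B\ell=\lambda\ee$ for some number $\lambda$. It satisfies
$\ell=\ee+O(\delta)$, and it suffices to prove $\lambda>0$.
By (\ref{M}), $\lambda=b\mu+O(\delta)$, which is positive if $\mu\ge1/2$.

If $\mu<1/2$, then $|p_y|\ge1/(2|\kappa|\tau)$.
By (\ref{new}), (\ref{low}), and $\ee\cdot\mathcal Dw=\ee\cdot\mathcal Dz$,
\[
\lambda p_y=\ell\cdot Bw_y=-\mu\,\ell\cdot(A^0w_\tau+\rho\mathcal Dw)
=\mu\bigl(bp_y+O(\delta)\bigr).
\]
Thus $\lambda=\mu(b+O(\delta))>0$. \qed

\subsection{Energy estimate}
Let $\mathcal P'$ be the linearization of $\mathcal P$ at $w$, including the
dependence of $X$ on $w$. For $|\alpha|\le20$, apply $Z^\alpha$ to the two
expressions in (\ref{str}), which vanish. The terms with $|\alpha|+1$
derivatives are those of the linearized expressions at $Z^\alpha w$.
The others are estimated as in (\ref{tr}). We get
$\mathcal P'[Z^\alpha w]=R_\alpha$, where
\begin{equation}\label{R}
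|\ee\cdot R_\alpha|\le C\la^C\bigl(|z|_{20}+\beta|w|_{20}\bigr),\qquad
|\Pi R_\alpha|\le C\la^C|w|_{20}.
\end{equation}
Introduce the good unknown
\[
\dot w_\alpha=Z^\alpha w-\kappa\tau(Z^\alpha p)\frac{w_y}\mu
=\dot p_\alpha\ee+\dot z_\alpha .
\]
Its components are $\dot p_\alpha=Z^\alpha p/\mu$ and
$\dot z_\alpha=Z^\alpha z-\kappa\tau\dot p_\alpha z_y$.
Let $\dot w,\dot p,\dot z$ denote the collections over $|\alpha|\le20$. Then
\begin{equation}\label{cmp}
|w|_{20}\le C\la|\dot w|,\qquad |z|_{20}\le C|\dot z|+C\beta|\dot w| .
\end{equation}
A variation $Z^\alpha w$ at fixed $y$ is the variation $\dot w_\alpha$ at
fixed $s$. Since $w$ solves (\ref{phys}), linearizing (\ref{phys}) and
multiplying by $\mu$ gives
\begin{equation}\label{lin}
\mu(A^0\partial_\tau+\rho\mathcal D)\dot w_\alpha+B\partial_y\dot w_\alpha
+\mathcal C\dot w_\alpha=R_\alpha,
\end{equation}
where
\[
\mathcal Ch=r^{-1}DA^0(w/r)[h]\bigl(\mu w_\tau+(t-X_\tau)w_y\bigr)
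=DA^0(0)[h]w_y+O(\la^Ct^{-1}|h|).
\]
Define
\[
\mathcal E(\tau)=\sum_{|\alpha|\le20}\int_{\mathcal M}
e^{-y}\mu\,\dot w_\alpha\cdot A^0\dot w_\alpha\,dy\,d\omega .
\]
Then $\mathcal E(0)\le C\eta^2$ and
$\mathcal E\ge\frac12\int e^{-y}\mu|\dot w|^2$.
Multiply (\ref{lin}) by $2e^{-y}\dot w_\alpha$ and integrate.
The boundary term at $y=s_0+2$ has the favorable sign by Lemma \ref{pos}.
Therefore
\begin{equation}\label{en}
\mathcal E'\le\sum_\alpha\int_{\mathcal M}e^{-y}\,\dot w_\alpha\cdot
\bigl((H-B-2\mathcal C)\dot w_\alpha+2R_\alpha\bigr),
\end{equation}
with $H=\partial_\tau(\mu A^0)+M_y+A(\nabla_\omega(\mu\rho))$.
Because $\rho$ is a function of $(t,X)$, we have
$\mu\nabla_\omega\rho=\rho_y\nabla_\omega X$. Hence
\[
H=\mu\partial_\tau A^0+(t-X_\tau)\partial_yA^0
=DA^0(0)[w_y]+O(\la^Ct^{-1}).
\]
The coefficient of $\dot p_\alpha^2$ in the form $H-2\mathcal C$ is thus
$-\kappa p_y+O(\la^C\beta)$. By (\ref{M}), (\ref{R}), and (\ref{cmp}),
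the summed integrand of (\ref{en}), without its weight, is at most
\[
-\kappa p_y|\dot p|^2-(1-c)t|\dot z|^2
+C\la^C\bigl(|\dot z||\dot w|+\beta|\dot w|^2\bigr).
\]
The second term absorbs the mixed term. We conclude that
\[
\mathcal E'\le\int_{\mathcal M}e^{-y}\,Q\,|\dot w|^2,\qquad
Q:=(-\kappa p_y)_++Ce^{-\tau/8}.
\]

Recall that $-\kappa p_y=(1-\mu)/\tau$ and $|p_y|\le\eta^{1/2}$.
Where $\mu\ge1/2$, it follows that $Q/\mu\le C/(1+\tau)$.
Where $\mu<1/2$, we have $\tau\ge C^{-1}\eta^{-1/2}$, so $Q\le2/\tau$ for
small $\eta$. There (\ref{mu}) gives
$Q/\mu\le4/\tau+4/(\tau_*-\tau)$. Consequently,
\[
\mathcal E'\le\Bigl(\frac C{1+\tau}+\frac8{\tau_*-\tau}\Bigr)\mathcal E .
\]
Gronwall's inequality, (\ref{mu}), and (\ref{cmp}) now yield
\begin{equation}\label{top}
\bigl\||w|_{20}(\tau)\bigr\|_{L^2(\mathcal M)}
\le C\eta\langle\tau_*\rangle^C
\Bigl(\frac{\tau_*}{\tau_*-\tau}\Bigr)^{9/2},\qquad 0\le\tau<\tau_* .
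\end{equation}

\subsection{End of the proof of Proposition \ref{front}}
For $|\alpha|\le15$, expand $Z^\alpha w(\tau_*)$ at $\tau=0$ by Taylor's
formula, with remainder
\[
\frac1{4!}\int_0^{\tau_*}(\tau_*-\tau)^4\,\partial_\tau^5Z^\alpha w\,d\tau .
\]
The singularity in (\ref{top}) is integrable against this kernel. Hence
$\||w|_{15}(\tau_*)\|_{L^2}\le C\eta\langle\tau_*\rangle^C$.
Every point of the bootstrap interval may serve as $\tau_*$.
By the Sobolev embedding on $\mathcal M$, we get $|w|_{13}\le C\eta\la^C$
on the whole interval.

Integrating the second inequality of (\ref{tr}) from $y=-3$ gives
$|z|_{12}\le C\eta\la^Ct^{-1}$. The first inequality then gives
$|p_\tau|_{11}\le C\eta\la^C\beta$, so $|p|_{11}\le C\eta$.
For small $\eta$, the last two bounds in (\ref{boot}) are strictly improved,
and $\nabla u$ stays well inside the prescribed neighborhood.

The coordinates persist as long as $u$ is smooth. Indeed, $X$ is locally
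Lipschitz up to the end of the interval, and
\[
\partial_s(s-\beta-\kappa\tau p)=1/\mu\ge1/(1+\tau).
\]
The left side is finite before the time $T$. So the implicit function theorem
extends $X$ smoothly, with $\mu>0$. It follows that (\ref{boot}) holds on
$[0,\tau_1]$.

The inequality $\mu(\tau_1)>0$ means $\kappa p_y(\tau_1)>-1/\tau_1$.
By (\ref{low}), $\kappa p_y(\tau_2)\ge-\tau_1^{-1}-e^{-\tau_2/4}$.
For $\tau\le\tau_2\le\eta^{-1/4}$, we have $\mu\ge1/2$ and
$|\kappa\tau|\,|p|_1\le1$. In particular, the coordinates cover
$-1\le s\le s_0+1$. Since $\partial_s=\mu^{-1}\partial_y$, both (\ref{P1})
and (\ref{P2}) follow. \qed

\section{Proof of Theorem \ref{T1}}
Take $\varepsilon_0\le1$. By interpolation,
$\|(\nabla f,g)\|_{H^{22}}\le\eta:=E^{1/46}$. Set
\[
\zeta=\eta^{1/4},\qquad \tau_2=8\log(1/E),\qquad t_2=T_0E^{-8}.
\]
If $\varepsilon_0$ is small, then $\zeta$ is small and $\zeta\tau_2\le1$.
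Suppose that $T>T_0e^{\tau_1}$ for some $\tau_1\ge\tau_2$, and put
$h=\tau_1^{-1}+E^2$. Proposition \ref{front} gives
\begin{equation}\label{one}
\kappa\,\partial_sp\ge-2h,\qquad |z|\le E^4\qquad
(t=t_2,\ -1\le s\le s_0+1).
\end{equation}

\subsection{The linear pressure wave is small}
Let $\bar u$ solve $L\bar u=0$ with the data $(f,g)$. By (\ref{P1}),
$|Lu|\le C\zeta^2\lt^{-1}|\nabla u|$ on $\Omega_t$ for $t\le t_2$.
The time integral of $\zeta^2\lt^{-1}$ is at most $C\zeta$.
Hence (\ref{ext}) and Gronwall's inequality give
\begin{equation}\label{diff}
\|\partial(u-\bar u)(t)\|_{L^2(\Omega_t)}\le C\zeta\sqrt E,\qquad
0\le t\le t_2 .
\end{equation}
The function $\dv\bar u$ solves the wave equation with speed $1$.
By Huygens' principle it is supported in $|s|\le1$.
So (\ref{pz}) and (\ref{diff}) imply
$\|p(t_2)\|_{L^2([1,2]\times S^2)}\le C\zeta\sqrt E$.
Since $p=0$ at $s=-1$, we find from (\ref{one}) that
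\[
-4h\le\kappa p(s,\omega)\le\kappa p(s',\omega)+6h,\qquad
-1\le s\le1\le s'\le2 .
\]
Thus $\|p(t_2)\|_{L^2([-1,1]\times S^2)}\le C(\zeta\sqrt E+h)$.
By (\ref{pz}) and (\ref{diff}) again, the same bound holds for
$\|\dv\bar u(t_2)\|_2$.

By Plancherel's theorem and the Riemann--Lebesgue lemma,
$\|\dv\bar u(t)\|_2^2$ tends to $\Theta^2/2$ as $t\to\infty$, where
\[
\Theta^2:=\|\dv f\|_2^2+\|(-\Delta)^{-1/2}\dv g\|_2^2 .
\]
By Lemma \ref{Duf}, it equals this limit for all $t\ge1$. We have proved
\begin{equation}\label{Theta}
\Theta\le C\bigl(\zeta\sqrt E+\tau_1^{-1}\bigr).
\end{equation}
The assumption $\gamma\ne0$ has not been used so far.

\subsection{The pressure wave generated by the shear wave}
Now take $\tau_1=\Lambda/E$, with a constant $\Lambda\ge1$ to be chosen.
Then $\Theta\le C\zeta\sqrt E$. Let $v$ solve $Lv=0$ with the data
$(f-\mathcal B\dv f,\ g-\mathcal B\dv g)$ provided by Lemma \ref{Bog}.
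Then $v$ satisfies the assumptions of Lemma \ref{mem}, and
\begin{equation}\label{uv}
\|\partial(u-v)(t)\|_{L^2(\Omega_t)}\le C\zeta\sqrt E\quad(t\le t_2),
\qquad E_v\ge c^2E/4 .
\end{equation}
For $t\ge T_0$, the function $v$ vanishes on $\Omega_t$.

Let $\sigma$ be the sign of $\kappa\gamma$. Choose $\varphi\in C^\infty(\R)$
with
\[
\varphi''=\sigma\ \text{ on }(-\infty,s_0],\qquad
\varphi\ge0\ \text{ on }[-1,\infty),\qquad
\varphi=0\ \text{ on }[s_0+1,\infty).
\]
For either sign, a cutoff of $(s_0+1)^2+\sigma s^2/2$ will do. Define
\begin{gather*}
\Psi=\frac{\varphi(t-r)-\varphi(t+r)}r
=-\frac1{2\pi}\int_{S^2}\varphi'(t-\nu\cdot x)\,d\nu,\\
I(t)=\int\bigl(\partial_tu\cdot\nabla\Psi+(\dv u)\,\partial_t\Psi\bigr)dx .
\end{gather*}
The function $\Psi(t)$ is supported in $\Omega_t$, and $L\nabla\Psi=0$.
For $t+r\le s_0$ we have $\Psi=-2\varphi'(t)$, which is independent of $x$.
Therefore
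\[
I(0)=0,\qquad I'(t)=-\int N(\nabla u):\nabla^2\Psi\,dx .
\]
On the support of $u$ we have $|\nabla^2\Psi|\le C\lt^{-1}$.
By (\ref{uv}), the interval $[T_0,t_2]$ contributes at most
$C\zeta^2\tau_2E\le C\zeta E$ to $I(t_2)$.
On $[0,T_0]$ we may replace $N(\nabla u)$ by $N_2(\nabla v)$, with an error
$O(\zeta E)$.

The function $\varphi'''(t-\nu\cdot x)$ vanishes on the support of $v$ when
$t\le0$ or $t\ge T_0$. So the resulting integral may be extended to all
$t\in\R$. Since $\varphi'''$ is supported in $[s_0,s_0+1]$ and has integral
$-\sigma$, Lemma \ref{mem} gives
\[
I(t_2)=\frac1{2\pi}\int_{S^2}\int_\R\varphi'''(s)\,m(s,\nu)\,ds\,d\nu
+O(\zeta E)=-\frac{\sigma\gamma E_v}{2c^2}+O(\zeta E).
\]
In particular,
\begin{equation}\label{neg}
\kappa I(t_2)\le-\tfrac18|\kappa\gamma|E+C\zeta E .
\end{equation}

On the other hand, $\Psi=\varphi(s)/r$ at $t=t_2$. By (\ref{pz}),
\[
I(t_2)=-\sqrt2\iint\varphi'p\,ds\,d\omega+O(E^4)
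=\sqrt2\iint\varphi\,\partial_sp\,ds\,d\omega+O(E^4).
\]
As $\varphi\ge0$ on the support of $p$, (\ref{one}) yields
$\kappa I(t_2)\ge-C(E/\Lambda+E^2)$.
This contradicts (\ref{neg}) if $\Lambda$ is large and $\varepsilon_0$ is
small. Hence $T\le T_0\exp(\Lambda/E)$, and Theorem \ref{T1} is proved. \qed

\begin{remark}
The case $\gamma=0$ is not settled here when the data are divergence-free or
nearly so. It includes the Hadamard materials
$W=c^2|F|^2/2+\phi(\det F)$, $F=I+G$.
Also, the proof shows that a smooth solution cannot exist beyond the stated
time, however $W$ is defined for large strains, but it does not describe
the first singularity.
\end{remark}

\section{Proof of Theorem \ref{T2}}
In this section, constants may also depend on $(f,g)$.
The lower bound in (i) is the theorem of John \cite{J88}.
For the upper bound, note that $\Theta$ and $\sqrt E$ are positive multiples
of $\varepsilon$, while $\zeta\to0$. So (\ref{Theta}) forces
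$\tau_1\le C/\varepsilon$. The upper bound in (ii) is Theorem \ref{T1}.
It remains to prove the lower bound in (ii).

\subsection{Commutation and decay}
Let $\Gamma$ range over $\partial_t$, $\partial_j$, the generators
$\tilde\Omega_j$ of simultaneous rotations, and $t\partial_t+r\partial_r-1$.
They generate symmetries of (\ref{eq}). For a word $\alpha$, the function
$u_\alpha=\Gamma^\alpha u$ therefore satisfies $Lu_\alpha=\dv N_\alpha$, where
$N_\emptyset=N(\nabla u)$ and otherwise
\[
N_\alpha=\sum D^kN(\nabla u)
[\nabla u_{\alpha_1},\dots,\nabla u_{\alpha_k}].
\]
The sum is over the partitions of $\alpha$ into nonempty subwords.

Write $u=u^P+u^S$ for the decomposition into a gradient and a divergence-free
field. It commutes with $\Gamma$. Put $c_P=1$ and $c_S=c$. For $i=P,S$, the
field $(\partial_t^2-c_i^2\Delta)u^i_\alpha$ is the corresponding orthogonal
projection of $\dv N_\alpha$. Set
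\begin{gather*}
U^i_k=\sum_{|\alpha|\le k}\|\partial u^i_\alpha\|_2,\qquad U_k=U_k^P+U_k^S,\\
F_k=\lt\sum_{|\alpha|\le k}\|\dv N_\alpha\|_2,\qquad Y^i_k=U^i_k+F_{k-1}.
\end{gather*}
Let $\mathcal K_i=\{|r-c_it|<\varrho t\}$ with $\varrho=\min\{c,1-c\}/3$.
These two sets are disjoint. The following is a version of the estimates
in \cite{KS}.

\begin{lemma}\label{dec}
We have
\[
\|\nabla u^i_\alpha\|_{L^6(\R^3\setminus\mathcal K_i)}
\le C\lt^{-1}Y^i_{|\alpha|+1},\qquad
\|\nabla u^i_\alpha\|_\infty\le C\lt^{-1}Y^i_{|\alpha|+3}.
\]
\end{lemma}

{\it Proof.} By the Sobolev embedding we may assume $t\ge1$.
Let $\phi$ be a component of $u^i_\alpha$. Put $S=t\partial_t+r\partial_r$,
and let $\Omega_j$ be the scalar rotation fields. Then
\[
(c_i^2t^2-r^2)\Delta\phi=-t^2(\partial_t^2-c_i^2\Delta)\phi
+tS\phi_t-rS\phi_r-2r\phi_r-\sum_j\Omega_j^2\phi .
\]
Hence $\||c_it-r|\Delta\phi\|_2\le CY^i_{|\alpha|+1}$.
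Let $\chi(r/t)$ be a smooth cutoff which vanishes near $r=c_it$ and equals
$1$ outside $\mathcal K_i$. The divergence and the curl of $\chi\nabla\phi$,
and hence its gradient, have $L^2$ norm at most $Ct^{-1}Y^i_{|\alpha|+1}$.
This gives the first estimate.

Applying the same bound to $\nabla\phi$ and using $W^{1,6}\subset L^\infty$,
we get the second estimate outside $\mathcal K_i$. On $\mathcal K_i$ it
follows from the standard inequality
$r|\psi|\le C\sum_{j\le1,\,|\alpha'|\le2}\|\nabla^j\Omega^{\alpha'}\psi\|_2$.
\qed

\subsection{Estimates of higher order}
The linear solution with our data is divergence-free. Thus
$U_{16}(0)\le C\varepsilon$ and $U^P_{15}(0)\le C\varepsilon^2$.
Assume on some time interval that
\begin{equation}\label{B2}
U^S_{11}\le M\varepsilon,\qquad U^P_{11}\le M\varepsilon^2 .
\end{equation}
Here $M$ is large and $\varepsilon$ is small depending on $M$.
Constants denoted by $C$ do not depend on $M$.

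Let $D=\sum_{|\alpha|\le8}\|\nabla u_\alpha\|_\infty$.
By the Sobolev embedding, $D\le CM\varepsilon\le1$.
In a product of total length at most $17$, at most one factor has length
greater than $8$. Hence $F_{k-1}\le C\lt DU_k$ for $k\le16$.
Lemma \ref{dec} gives $\lt D\le CU_{11}(1+\lt D)$, so that
$D\le CM\varepsilon\lt^{-1}$.

The usual energy
\[
\sum_{|\alpha|\le16}\int\bigl(|\partial_tu_\alpha|^2
+D\Sigma(\nabla u)\nabla u_\alpha:\nabla u_\alpha\bigr)dx
\]
is equivalent to $U_{16}^2$, and its derivative is at most $CDU_{16}^2$.
Therefore $U_{16}\le C\varepsilon\lt^{1/30}$ and
$F_{15}\le CM\varepsilon^2\lt^{1/30}$. The linear energy inequality for
$u^P_\alpha$ then gives
\begin{equation}\label{Y}
Y^S_{15}\le C\varepsilon\lt^{1/30},\qquad
Y^P_{15}\le CM\varepsilon^2\lt^{1/30}.
\end{equation}
Interpolating Lemma \ref{dec} with the $L^2$ bound, we obtain for
$|\alpha|\le12$
\begin{equation}\label{L3}
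\|\nabla u^i_\alpha\|_3\le C\lt^{-1/3}Y^i_{15},\qquad
\|\nabla u^i_\alpha\|_{L^3(\R^3\setminus\mathcal K_i)}
\le C\lt^{-1/2}Y^i_{15}.
\end{equation}

\subsection{Estimates of lower order}
For $|\alpha|\le11$ we have
\[
\frac12\frac d{dt}\int\bigl(|\partial_tu^i_\alpha|^2
+c_i^2|\nabla u^i_\alpha|^2\bigr)dx
=-\int N_\alpha:\nabla\partial_tu^i_\alpha\,dx .
\]
The terms of $N_\alpha$ of degree at least three contribute at most
$CD^2U_{11}Y^i_{15}$. With $\mathcal T=D^3W(0)$, the quadratic terms give
\[
-\frac12\sum\int\mathcal T\bigl(\nabla\partial_tu^i_\alpha,
\nabla u^j_{\alpha'},\nabla u^k_{\alpha''}\bigr)dx .
\]
The sum is over $j,k\in\{P,S\}$ and over the ordered splittings of $\alpha$
into two subwords, which may be empty. There are three cases.

{\it Both types occur among $i,j,k$.} At each point, one factor lies outside
its own set $\mathcal K$. By (\ref{L3}), the integral is bounded by
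$C\lt^{-7/6}Y^i_{15}Y^j_{15}Y^k_{15}$.

{\it All three are $S$.} The same bound holds. For $t\le1$, and outside
$\mathcal K_S$, it follows from (\ref{L3}). On $\mathcal K_S$, write each
factor as $\nabla\psi$, where $\dv\psi=0$. Then
\[
\nabla\psi=a\otimes\omega
+O\Bigl(r^{-1}\sum_{|\alpha'|\le1}|\tilde\Omega^{\alpha'}\psi|\Bigr),\qquad
a=\partial_r\psi-(\omega\cdot\partial_r\psi)\omega .
\]
By H\"older's inequality and $\dot H^1\subset L^6$, the error has norm at most
$Ct^{-1/2}Y^S_{15}$ in $L^3(\mathcal K_S)$. The form $\mathcal T$ vanishes on
any three matrices of the form $a\otimes\omega$ with $a\perp\omega$.
Indeed, the rotation by $\pi$ about $\omega$ preserves $\mathcal T$ and
reverses the sign of each.

{\it All three are $P$.} By Lemma \ref{dec}, (\ref{B2}), and
$F_{10}\le CM^2\varepsilon^2$,
\[
D^P:=\sum_{|\alpha|\le8}\|\nabla u^P_\alpha\|_\infty
\le CM^2\varepsilon^2\lt^{-1}.
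\]
If $|\alpha|\le10$, the integral is at most $CD^P(U^P_{11})^2$.
If $|\alpha|=11$ and both subwords are nonempty, we get this bound after
integrating by parts in $x$. In the remaining terms, the symmetry of
$\mathcal T$ shows that the integral equals
\[
\frac12\frac d{dt}\int\mathcal T(\nabla u^P_\alpha,\nabla u^P_\alpha,
\nabla u^P)\,dx+O\bigl(D^P(U^P_{11})^2\bigr).
\]

We integrate in time and use (\ref{Y}), noting that $-7/6+3/30<-1$.
The result is
\[
(U^S_{11})^2\le C\varepsilon^2,\qquad
(U^P_{11})^2\le CM\varepsilon^4+C_M\varepsilon^5
+C_M\varepsilon^6\log(2+t).
\]
Fix $M$ large. For small $\varepsilon$, these bounds strictly improve
(\ref{B2}) as long as $C_M\varepsilon^2\log(2+t)\le1$. On that interval
$\nabla u$ is small and $U_{16}$ is bounded, so the solution can be continued.
This proves $\log T_\varepsilon\ge C^{-1}\varepsilon^{-2}$ and completes the
proof of Theorem \ref{T2}. \qed

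\end{document}
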